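\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Cs}{$\mathrm{C}^*$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\bi}{\mathbf{i}}

\title[A simple nuclear \Cs-algebra which is not ASH]{A simple, stably finite, nuclear \Cs-algebra which is not approximately subhomogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

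\begin{abstract}
We study the approximation of simple nuclear \Cs-algebras by subalgebras of finite nuclear dimension. We first show that finite nuclear dimension restricts the long iterated commutators of loops in the unitary group. We then use a relative Euler class to detect such commutators in a family of nuclear algebras built from a shift space. Finally, we assemble these algebras into a simple, separable, unital, nuclear, quasidiagonal \Cs-algebra which satisfies the UCT, has a unique tracial state, and does not have locally finite nuclear dimension. In particular, a simple stably finite nuclear \Cs-algebra need not be approximately subhomogeneous.
\end{abstract}

\maketitle

\section{Introduction}

Approximately subhomogeneous (ASH) algebras are the standard models for simple, separable, stably finite, nuclear \Cs-algebras. They exhaust the stably finite algebras covered by the classification theorem, and they also include the unclassifiable examples of Villadsen and Toms. Much of the regularity theory was built on this local structure. Tikuisis and Toms computed the Cuntz semigroup of a simple ASH algebra of slow dimension growth \cite{TT}. The passage from such a computation to $\mathcal Z$-stability, due to Winter \cite{Winter} and to Tikuisis \cite{Tikuisis}, requires only \emph{locally finite nuclear dimension}, a weaker property which all ASH algebras have. Thiel's recent theorem on ranks of operators gives the Toms--Winter conjecture under the same hypothesis \cite{Thiel}.

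Two basic questions have remained, even after the proofs of that conjecture in general \cite{EHSSTW,OpenAI}. Is every simple, separable, stably finite, nuclear \Cs-algebra ASH? Does every such algebra at least have locally finite nuclear dimension? Both are recorded as open in the introduction of \cite{EHSSTW}. We answer both in the negative. Theorem \ref{Main} provides a simple, separable, unital, nuclear, quasidiagonal \Cs-algebra $A$, with a unique tracial state and satisfying the UCT, together with three projections in $A$ which cannot be approximated inside any subalgebra of finite nuclear dimension. The failure persists for every algebra which is stably isomorphic or homotopy equivalent to $A$.

The difficulty is that a subalgebra is only asked to contain a finite set approximately, and its dimension may then be as large as it likes. We therefore need infinitely many obstructions, all carried by one finite set and all stable under perturbation. A projection $p$ gives a loop $z\mapsto 1+(z-1)p$ of unitaries, and our obstructions are the iterated commutators of three such loops. In an algebra of nuclear dimension $d$, a commutator of length $k$ vanishes rationally in all representations of dimension up to a bound which is exponential in $k$. What remains of it is supported on a controlled number of cones over large matrix algebras. In our example, the commutator of length $k$ is detected by carrying a vector from one end of a chain of $k+1$ sites to the other, and an Euler class shows that it cannot be supported in that way.

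Outside the simple setting, Liu and Zhang have constructed a strongly quasidiagonal nuclear extension which is not locally subhomogeneous \cite{LiuZhang}. Their algebra is $\mathcal Z$-stable, which a simple example without locally finite nuclear dimension cannot be \cite{CETWW}. Several of our ingredients have precedents. The bound on commutators descends from G.~W.~Whitehead's theorem that the homotopy classes of maps from a finite-dimensional complex into a connected group form a nilpotent group \cite{Whitehead}. Our building blocks are orbit-breaking algebras in the sense of Putnam \cite{Putnam}, formed for a shift which is far from minimal. We make them simple by adding finite-dimensional representations, as Dadarlat did in \cite{Dadarlat}, and we twist these by line bundles in order to protect an Euler class, following Villadsen \cite{Villadsen}. Independent line bundles along an orbit were used by Giol and Kerr \cite{GiolKerr}.

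The paper is arranged as follows. Section \ref{PrelimSect} collects the results that we quote. Section \ref{CommSect} establishes the restriction imposed by finite nuclear dimension. The building blocks are introduced in Section \ref{ChainSect}, and the invariant which detects commutators in them is defined in Section \ref{EulerSect}. In Section \ref{SimpleSect} we construct the simple algebra and prove the main theorem.

\section{Preliminaries}\label{PrelimSect}

Recall from \cite{WZ} that $\dn B\le d$ if the identity map of $B$ is a point-norm limit of maps $\sum_{l=0}^d\varphi_l\psi_l$, where $\psi_l\colon B\to F_l$ and $\varphi_l\colon F_l\to B$ are completely positive contractions, $F_l$ is finite-dimensional, and $\varphi_l$ has order zero. All order zero maps below are completely positive contractions. A \Cs-algebra has \emph{locally finite nuclear dimension} if each of its finite subsets can be approximated arbitrarily well within a subalgebra of finite nuclear dimension. Finitely generated subhomogeneous algebras have finite nuclear dimension \cite{NgWinter}, so ASH algebras, and more generally locally subhomogeneous algebras, have this property. We shall use the following facts, in which $B$ is separable.

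\begin{enumerate}
\item[(N1)] Nuclear dimension does not increase on passing to quotients, hereditary subalgebras or stabilizations. If $B$ has continuous trace, then $\dn B$ is the covering dimension of $\Prim(B)$ \cite[Section 2]{WZ}.
\item[(N2)] If $\dn B\le d$ and every irreducible representation of $B$ has dimension greater than $r$, then the algebras $F_l$ above can be chosen so that all of their simple summands have size greater than $r$ \cite[Proposition 3.4]{WZ}.
\item[(N3)] Cones over finite-dimensional \Cs-algebras are projective \cite{Loring}. Hence an order zero map on a finite-dimensional algebra lifts, as an order zero map, from any quotient. If its codomain is the closure of an increasing union of subalgebras, then it can be approximated by order zero maps into those subalgebras.
\end{enumerate}

Let $U(B)$ be the group of unitaries $u$ in the unitization of $B$ with $u-1\in B$, in the norm topology. When $B$ is unital, we identify it with the usual unitary group. The functors $\pi_j(U(\,\cdot\,))$ commute with sequential inductive limits, and an ideal $J\subseteq B$ gives a long exact sequence
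\[
\cdots\to\pi_{j+1}(U(B/J))\overset{\partial}{\to}\pi_j(U(J))\to\pi_j(U(B))\to\pi_j(U(B/J))\to\cdots;
\]
see \cite{Thomsen}. For $j\geq1$ we put $G_j(B):=\pi_j(U(B))\otimes\Q$. Recall that $G_j(M_s)=0$ when $j$ is even.

For a projection $q\in B$, define a loop in $U(B)$ by
\[ \gamma_q(z):=1+(z-1)q,\qquad z\in\T. \]
Let $N=J/J'$ be a subquotient of $B$, so that $U(B)$ acts on $U(N)$ by conjugation. If $w\colon S^j\to U(N)$ is a based map, then
\[ (z,x)\mapsto\gamma_q(z)w(x)\gamma_q(z)^{-1}w(x)^{-1} \]
defines a based map from $\T\wedge S^j=S^{j+1}$ to $U(N)$. For $j\ge1$ this gives a homomorphism
\[ T_q\colon\pi_j(U(N))\to\pi_{j+1}(U(N)), \]
and we use the same symbol for its rationalization. It commutes with the maps induced by inclusions and quotients of subquotients. The same formula, applied to a map of a disc, shows that it commutes with the boundary maps $\partial$ up to sign. It depends only on the homotopy class of the projection $q$.

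When $N=B$, the map $T_q$ is the Samelson product with $[\gamma_q]$. Write $h$ for the Hurewicz map into $H_*(U(B);\Q)$, and $x_q:=h([\gamma_q])$. Samelson's theorem \cite{Samelson} says that, for $\xi\in\pi_j(U(B))$,
\begin{equation}\label{SamelsonEq}
h(T_q\xi)=\pm\big(x_q\,h(\xi)-(-1)^j\,h(\xi)\,x_q\big),
\end{equation}
where the products are induced by the multiplication of $U(B)$.

All homology and cohomology will have rational coefficients. The Euler class of a complex vector bundle $W$, that is, its top Chern class, is denoted by $\eu(W)$. If $s$ is a section of a complex vector bundle over $X$ which does not vanish on $X_0\subseteq X$, then pulling back the Thom class along $s$ gives the \emph{relative Euler class} $\eu(s)\in H^*(X,X_0)$. If $0$ denotes the zero section of a second bundle $W$, then $\eu(s\oplus0)=\eu(s)\,\eu(W)$.

\section{Commutators and nuclear dimension}\label{CommSect}

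Throughout this section, $B$ is a separable \Cs-algebra with $\dn B\le d<\infty$.

\begin{defn}
Let $N$ be a subquotient of $B$. The \textbf{commutator length} $\nu(N)$ is the least integer $\ell\ge0$ such that $T_{q_\ell}\cdots T_{q_1}$ vanishes on $G_j(N)$ for all $j\ge1$ and all projections $q_1,\dots,q_\ell\in B$. If there is no such integer, then $\nu(N):=\infty$.
\end{defn}

We call $T_{q_\ell}\cdots T_{q_1}$ a word of length $\ell$. A class which vanishes in a quotient comes from the corresponding ideal, and so
\begin{equation}\label{Subadditive}
\nu(N)\le\nu(J)+\nu(N/J)
\end{equation}
for every ideal $J$ of $N$. If $N$ is a matrix algebra, then $\nu(N)\le1$, since one of $G_j(N)$ and $G_{j+1}(N)$ is zero.

\begin{lemma}\label{Layer}
Let $m>0$, and let $N$ be a subquotient of $B$ all of whose irreducible representations have dimension in $(m,2m]$. Then $\nu(N)\le2^{d+1}-1$.
\end{lemma}

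\begin{proof}
We first check that $X:=\Prim(N)$ is Hausdorff. Two inequivalent irreducible representations give a surjection $N\to M_a\oplus M_b$ with $a,b>m$. By (N3), it has an order zero section $\varphi$. The irreducible representations which do not vanish on $\varphi(M_a)$ form an open set, as do those which do not vanish on $\varphi(M_b)$. These sets separate our two points, because a representation lying in both would have dimension at least $a+b>2m$.

The representations of a given dimension form the spectrum of a homogeneous subquotient of $B$. By (N1), this is a $\sigma$-compact set of dimension at most $d$. The countable sum theorem now shows that the one-point compactification $X^+$, a compact metrizable space, has dimension at most $d$. (For the dimension theory used here, see \cite{Engelking}.) For a locally closed set $K\subseteq X^+$, let $N(K)$ be the subquotient of $N$ with spectrum $K\cap X$. We prove by induction on $e\geq-1$ that
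\[ \nu(N(K))\le2^{e+1}-1\quad\text{whenever $K$ is compact and }\dim K\le e. \]
For $e=-1$ the set $K$ is empty and there is nothing to prove.

Let $e\geq0$, let $\xi\in G_j(N(K))$, and put $\eta:=T_q\xi$ for a projection $q\in B$. For $x\in K$, the algebra $N(\{x\})$ is zero or a matrix algebra, so $\eta$ vanishes in it. It is also the inductive limit of the algebras $N(K')$ as $K'$ shrinks through closed neighbourhoods of $x$ in $K$. Thus $\eta$ vanishes on one of these neighbourhoods. Covering dimension and small inductive dimension agree for $K$, so we can cover $K$ by relatively open sets $V_1,\dots,V_s$ such that $\eta$ vanishes on each $\overline{V_a}$ and each boundary $\partial V_a$ has dimension at most $e-1$. Set
\[ L:=\bigcup_a\partial V_a,\qquad O_a:=V_a\setminus\big(L\cup\overline{V_1}\cup\dots\cup\overline{V_{a-1}}\big). \]
Then $L$ is compact and $\dim L\le e-1$. The sets $O_a$ are open in $K$ and partition $K\setminus L$, so $\overline{O_a}\setminus O_a\subseteq L$.

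Let $T'$ and $T''$ be words of length $2^e-1$. By the inductive hypothesis, $T'\eta$ vanishes on $L$. It is therefore the image of an element
\[ (\eta_a)_a\in\bigoplus_aG_*(N(O_a))=G_*(N(K\setminus L)). \]
Now $T'\eta$ vanishes on $\overline{O_a}$, and $\overline{O_a}$ does not meet $O_b$ for $b\ne a$. Hence $\eta_a$ maps to zero in $G_*(N(\overline{O_a}))$, and so $\eta_a=\partial\zeta_a$ for some $\zeta_a\in G_{*+1}(N(\overline{O_a}\setminus O_a))$. The inductive hypothesis gives $T''\zeta_a=0$, whence $T''\eta_a=0$. Thus $T''T'T_q\xi=0$. Since $T''T'T_q$ is an arbitrary word of length $2^{e+1}-1$, the induction is complete. The lemma is the case $K=X^+$.
\end{proof}

Let $e_{ab}$ denote the standard matrix units.

\begin{lemma}\label{Cones}
Let $r\ge1$ and $R:=(d+1)(2r+1)$. Let $I$ be an ideal of $B$ all of whose irreducible representations have dimension greater than $r$. For every positive contraction $a\in I$ and every $\epsilon>0$, there are order zero maps $\theta_1,\dots,\theta_R\colon M_{r+1}\to I$ such that
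\[ a\le\epsilon+\sum_{i=1}^R\theta_i(e_{11}). \]
\end{lemma}

\begin{proof}
By (N1) and (N2), there are order zero maps $\varphi_l\colon F_l\to I$, for $l=0,\dots,d$, such that $a\le\epsilon+\sum_l\varphi_l(1)$ and each simple summand of $F_l$ has size greater than $r$. Every integer greater than $r$ is a sum of integers in $[r+1,2r+1]$. After restricting to a unital subalgebra, we may therefore assume that $F_l=\bigoplus_bM_{s_b}$ with $r+1\le s_b\le2r+1$.

For $1\le j\le2r+1$, choose a $*$-homomorphism $\sigma_{l,j}\colon M_{r+1}\to F_l$ which sends $e_{11}$ to the sum of the $j$-th diagonal matrix units of those summands with $s_b\ge j$. Then $\sum_j\sigma_{l,j}(e_{11})=1$, so the $R$ maps $\varphi_l\circ\sigma_{l,j}$ are as required.
\end{proof}

\begin{prop}\label{Support}
Let $k,r\ge1$ satisfy $k>2^{d+1}(1+\lceil\log_2r\rceil)$, and put $R:=(d+1)(2r+1)$. Let $q_1,\dots,q_k\in B$ be projections. Then some positive multiple of
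\[ \xi:=T_{q_k}\cdots T_{q_2}[\gamma_{q_1}]\in\pi_k(U(B)) \]
is represented by a map $w\colon S^k\to U(B)$ for which there are order zero maps $\theta_1,\dots,\theta_R\colon M_{r+1}\to B$ with
\[ |w(x)-1|^2\le\frac34+4\sum_{i=1}^R\theta_i(e_{11})\qquad\text{for all }x\in S^k. \]
\end{prop}

\begin{proof}
Let $I_m$ be the intersection of the kernels of the irreducible representations of $B$ of dimension at most $m$, with $I_{1/2}=B$. Put $s:=\lceil\log_2r\rceil$ and $I:=I_{2^s}$. Lemma \ref{Layer} applies to each of the $s+1$ subquotients
\[ I_{1/2}/I_1,\quad I_1/I_2,\quad I_2/I_4,\quad\dots,\quad I_{2^{s-1}}/I_{2^s}. \]
By \eqref{Subadditive}, $\nu(B/I)\le k-1$. The image of $\xi$ in $\pi_k(U(B/I))$ is therefore a torsion element, and a positive multiple of $\xi$ is represented by a map $w\colon S^k\to U(I)$.

The elements $b_x:=|w(x)-1|^2$ form a compact subset of $I$, and $\|b_x\|\le4$. Choose a positive contraction $a\in I$ with $\|b_x-a^{1/2}b_xa^{1/2}\|<1/4$ for all $x$. Then $b_x\le4a+1/4$. Every irreducible representation of $I$ has dimension greater than $r$, so Lemma \ref{Cones}, with $\epsilon=1/8$, finishes the proof.
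\end{proof}

\section{\Cs-algebras of chains}\label{ChainSect}

Let $\Sigma$ be the compact space of sequences $(c_j,t_j)_{j\in\Z}$ such that
\[ c_j\in\{1,2,3\},\qquad t_j\in[0,1],\qquad c_j\ne c_{j+1}. \]
For a nonempty compact metrizable space $Y$, put $\Omega_Y:=\Sigma\times Y^\Z$. We picture a point $\omega=(c_j,t_j,y_j)_{j\in\Z}$ as a chain. The site $j$ carries the label $y_j$, and is joined to the site $j+1$ by a link with colour $c_j$ and parameter $t_j$. That link is \emph{broken} if $t_j\in\{0,1\}$.

Let $\sigma$ be the shift, $(\sigma\omega)_j=\omega_{j+1}$. Let $u\in C(\Omega_Y)\rtimes\Z$ be the canonical unitary, with $u^*au=a\circ\sigma$ for $a\in C(\Omega_Y)$. Each point $\omega$ gives a representation $\pi_\omega$ of the crossed product on $\ell^2(\Z)$ by
\[ \pi_\omega(a)\delta_j=a(\sigma^j\omega)\delta_j,\qquad\pi_\omega(u)\delta_j=\delta_{j+1}. \]
We regard $c_0$, $t_0$ and $y_0$ as functions on $\Omega_Y$.

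\begin{defn}
Put $g:=\sqrt{t_0(1-t_0)}\in C(\Omega_Y)$. The \textbf{chain algebra} of $Y$ is
\[ Q_Y:=\mathrm{C}^*\big(C(\Omega_Y),\,ug\big)\subseteq C(\Omega_Y)\rtimes\Z. \]
\end{defn}

Since $\pi_\omega(ug)\delta_j=\sqrt{t_j(1-t_j)}\,\delta_{j+1}$, we have the following key property.
\begin{equation}\label{Broken}
\text{If $t_j\in\{0,1\}$, then $\overline{\mathrm{span}}\{\delta_i:i\le j\}$ reduces $\pi_\omega(Q_Y)$.}
\end{equation}
A continuous surjection $Y'\to Y$ induces a unital embedding $Q_Y\to Q_{Y'}$.

\begin{prop}\label{ChainProps}
The algebra $Q_Y$ is separable, unital, nuclear and residually finite-dimensional, and it satisfies the UCT.
\end{prop}

\begin{proof}
For $m\ge0$, let $\Omega^{(m)}$ be the open set of points for which $t_0,\dots,t_{m-1}$ all lie in $(0,1)$. We have $(ug)^m=u^mg_m$, where $g_m\in C(\Omega_Y)$ is nonzero exactly on $\Omega^{(m)}$. Thus $Q_Y$ is the closed span of the spaces $u^mC_0(\Omega^{(m)})$ and their adjoints. It is therefore the \Cs-algebra of the open subgroupoid of $\Omega_Y\rtimes\Z$ consisting of the arrows which cross no broken link. This groupoid is second countable, Hausdorff, \'etale and amenable. So $Q_Y$ is nuclear \cite{ADR} and satisfies the UCT \cite{Tu}.

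The points $\omega$ with $t_j=0$ for all large $|j|$ are dense in $\Omega_Y$. The canonical faithful expectation onto $C(\Omega_Y)$ is given at $\omega$ by $a\mapsto\langle\pi_\omega(a)\delta_0,\delta_0\rangle$, so the representations $\pi_\omega$ at these points form a separating family. By \eqref{Broken}, each restricts on $Q_Y$ to a direct sum of finite-dimensional representations.
\end{proof}

For $i\in\{1,2,3\}$, let $\chi_i$ be the characteristic function of $\{c_0=i\}$. Adjacent links have different colours, so $\chi_iu\chi_i=0$. Hence $v_i:=\chi_i\sqrt{1-t_0}+u\chi_i\sqrt{t_0}$ satisfies $v_i^*v_i=\chi_i$. Its range projection
\[ p_i:=v_iv_i^*=\chi_i(1-t_0)+u\chi_it_0u^*+ug\chi_i+(ug\chi_i)^* \]
belongs to $Q_Y$, and is preserved by the embeddings $Q_Y\to Q_{Y'}$. The operator $\pi_\omega(p_i)$ is the projection onto the closed span of the orthonormal vectors
\begin{equation}\label{LinkVector}
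\sqrt{1-t_j}\,\delta_j+\sqrt{t_j}\,\delta_{j+1},\qquad\text{where }c_j=i.
\end{equation}

From now on we fix the colouring $\bar c$ given by $\bar c_1=3$, $\bar c_j=1$ for even $j$, and $\bar c_j=2$ for odd $j\neq1$. We also fix a base point of $Y$. Let $k\ge1$. To a point
\[ \zeta=(t_1,\dots,t_k,\,y_1,\dots,y_{k+1})\in Z:=[0,1]^k\times Y^{k+1} \]
we associate the point $\omega\in\Omega_Y$ which has colouring $\bar c$, has the listed coordinates, has all other $t_j$ equal to $0$, and has all other $y_j$ equal to the base point. By \eqref{Broken}, $\pi_\omega$ restricts to a representation $\pi_\zeta$ of $Q_Y$ on
\[ \C^{k+1}=\mathrm{span}\{\delta_1,\dots,\delta_{k+1}\}. \]
For each $a\in Q_Y$ the map $\zeta\mapsto\pi_\zeta(a)$ is continuous. The matrices $\pi_\zeta(p_i)$ depend only on $t=(t_1,\dots,t_k)$, and we denote them by $p_i(t)$.

For a word $\bi=(i_1,\dots,i_k)\in\{1,2,3\}^k$, consider the unit vector
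\[ \gamma_{p_{i_k}(t)}(z_k)\cdots\gamma_{p_{i_1}(t)}(z_1)\,\delta_1\in\C^{k+1},\qquad(z,t)\in\T^k\times[0,1]^k. \]
Let $s_\bi(z,t)\in\C^k$ consist of its first $k$ coordinates. By \eqref{Broken}, the last coordinate is zero when $t\in\partial[0,1]^k$, so $s_\bi$ does not vanish on the boundary. The manifold $\T^k\times[0,1]^k$ has dimension $2k$, and so $s_\bi$ has a degree, namely the value of $\eu(s_\bi)$ on the relative fundamental class.

\begin{lemma}\label{Degree}
The degree of $s_\bi$ is $\pm1$ if $\bi=(\bar c_1,\dots,\bar c_k)$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
Each of the $k$ unitary factors is tridiagonal, so $\delta_1$ can reach $\delta_{k+1}$ only by moving one step to the right every time. The last coordinate of our unit vector is therefore
\[ \prod_{j=1}^k\big\langle\gamma_{p_{i_j}(t)}(z_j)\delta_j,\,\delta_{j+1}\big\rangle. \]
By \eqref{LinkVector}, the $j$-th factor is $0$ if $i_j\ne\bar c_j$, and otherwise it is
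\[ \beta_j:=(z_j-1)\sqrt{t_j(1-t_j)}. \]
Thus $s_\bi$ has no zeros unless $\bi=(\bar c_1,\dots,\bar c_k)$, as we now assume. We have $|\beta_j|\le1$, with equality only at $(z_j,t_j)=(-1,1/2)$. So $s_\bi$ has exactly one zero, and it remains to find the local degree there.

Write $p_{\bar c_j}(t)=P_j+P_j'$, where $P_j$ is the rank one projection onto the vector \eqref{LinkVector} of the $j$-th link. The projection $P_j'$ annihilates $\delta_j$ and $\delta_{j+1}$. Near the zero, write $z_j=e^{\sqrt{-1}\vartheta_j}$ with $0<\vartheta_j<2\pi$, and replace the $j$-th unitary factor by
\[ \gamma_{P_j}(z_j)\,\gamma_{P_j'}\big(e^{\sqrt{-1}\lambda\vartheta_j}\big),\qquad\lambda\in[0,1]. \]
These unitaries are still tridiagonal, and the last coordinate of the resulting unit vector is still $\beta_1\cdots\beta_k$. The zero therefore stays fixed and isolated, and its local degree does not depend on $\lambda$. At $\lambda=1$ we have the map $s_\bi$. At $\lambda=0$ we have the map
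\[ (\alpha_1,\ \beta_1\alpha_2,\ \beta_1\beta_2\alpha_3,\ \dots,\ \beta_1\cdots\beta_{k-1}\alpha_k),\qquad\alpha_j:=t_j+(1-t_j)z_j. \]
At $(z_j,t_j)=(-1,1/2)$ we have $\beta_j=-1$, and $\alpha_j\colon\T\times[0,1]\to\C$ has a nondegenerate zero. The displayed map thus has invertible derivative at its zero, and the local degree is $\pm1$.
\end{proof}

\section{A relative Euler class}\label{EulerSect}

Let $Y$ be a product of finitely many complex projective spaces, possibly a point. Let $f\in M_N(C(Y))$ be a projection, with range bundle $V$. We regard $f$ as an element of $M_N(C(\Omega_Y))$ through the coordinate $y_0$, and define
\[ A(Y,f):=(1\oplus f)\,M_{1+N}(Q_Y)\,(1\oplus f). \]
This is a full corner of a matrix algebra over $Q_Y$, so it has all the properties listed in Proposition \ref{ChainProps}.

Fix $k\ge1$, and let $Z=[0,1]^k\times Y^{k+1}$ as before. Amplifying the representations $\pi_\zeta$ gives a continuous family of unital representations of $A(Y,f)$, still denoted by $\pi_\zeta$, on the fibres of the bundle
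\[ E:=\C^{k+1}\oplus W,\qquad W:=\bigoplus_{j=1}^{k+1}\mathrm{pr}_j^*V. \]
Here $\mathrm{pr}_j$ is the coordinate $y_j$. We view $W$ as a bundle over $Z$ or over $Y^{k+1}$, as convenient.

Put $\mathcal U:=U(A(Y,f))$. For $(v,\zeta)\in\mathcal U\times Z$, let $S(v,\zeta)$ be the component of $\pi_\zeta(v)\delta_1$ orthogonal to $\delta_{k+1}$. This defines a section $S$ of the bundle $\C^k\oplus W$ over $\mathcal U\times Z$. If $\zeta\in\partial Z$, then one of the $k$ links is broken. In that case \eqref{Broken} shows that $\pi_\zeta(v)\delta_1$ is orthogonal to $\delta_{k+1}$ for \emph{every} $v\in\mathcal U$, so that $S(v,\zeta)$ is a unit vector. We obtain a relative Euler class
\[ \eu(S)\in H^{2k+2\,\rank W}(\mathcal U\times Z,\ \mathcal U\times\partial Z). \]
Taking the slant product of $\eu(S)$ with a class in $H_k(\mathcal U)$ and with the fundamental class of $([0,1]^k,\partial[0,1]^k)$ gives a linear map
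\[ \kappa\colon H_k(\mathcal U)\to H^{2\,\rank W}(Y^{k+1}). \]

For three projections $q_1,q_2,q_3$ in a \Cs-algebra $B$, put
\[ \xi_k(q_1,q_2,q_3):=T_{q_{\bar c_k}}\cdots T_{q_{\bar c_2}}[\gamma_{q_3}]\in\pi_k(U(B)). \]

\begin{prop}\label{Detect}
Let $p_1',p_2',p_3'$ be any projections in $fM_N(Q_Y)f$, and put $\tilde p_i:=p_i\oplus p_i'\in A(Y,f)$. Then
\[ \kappa\big(h(\xi_k(\tilde p_1,\tilde p_2,\tilde p_3))\big)=\pm\eu(W). \]
\end{prop}

\begin{proof}
Write $x_i:=x_{\tilde p_i}\in H_1(\mathcal U)$. Up to sign, the product $x_{i_k}\cdots x_{i_1}$ is the image of the fundamental class of $\T^k$ under the map
\[ z\mapsto\gamma_{\tilde p_{i_k}}(z_k)\cdots\gamma_{\tilde p_{i_1}}(z_1). \]
These unitaries leave the summand $\C^{k+1}$ of $E$ invariant. The pullback of $S$ to $\T^k\times Z$ is therefore $s_\bi\oplus0$, and
\[ \kappa(x_{i_k}\cdots x_{i_1})=\pm\deg(s_\bi)\,\eu(W). \]
By \eqref{SamelsonEq}, the class $h(\xi_k(\tilde p_1,\tilde p_2,\tilde p_3))$ is a signed sum of $2^{k-1}$ such products. One of them is $x_{\bar c_k}\cdots x_{\bar c_1}$. In each of the others, the rightmost factor is $x_{\bar c_j}$ for some $j\ge2$, so that $i_1\ne3=\bar c_1$. The result follows from Lemma \ref{Degree}.
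\end{proof}

The next proposition shows how $\kappa$ responds to maps of the kind produced by Proposition \ref{Support}.

\begin{prop}\label{Vanish}
Suppose that $W=W'\oplus W''$ over $Y^{k+1}$, where $W''\neq0$ and $\C^{k+1}\oplus W'$ embeds in the trivial bundle of rank $r$. Let $w\colon S^k\to\mathcal U$ be a based map, and let $\theta_1,\dots,\theta_R\colon M_{r+1}\to A(Y,f)$ be order zero maps such that
\begin{equation}\label{SupportEq}
|w(x)-1|^2\le1+4\sum_{i=1}^R\theta_i(e_{11})\qquad\text{for all }x\in S^k.
\end{equation}
Then $\kappa(h([w]))\,\eu(W'')^R=0$.
\end{prop}

\begin{proof}
For $1\le i\le R$, consider the open set
\[ O_i:=\{\zeta\in Z:\pi_\zeta(\theta_i(e_{11}))\delta_1\ne0\}. \]
Since $\theta_i$ has order zero, $\theta_i(e_{a1})^*\theta_i(e_{b1})$ equals $\theta_i(e_{11})^2$ if $a=b$, and is zero otherwise. The $r+1$ sections $\zeta\mapsto\pi_\zeta(\theta_i(e_{a1}))\delta_1$ of $E$ are thus pairwise orthogonal, and none of them vanishes on $O_i$. As $E$ embeds in $\C^r\oplus W''$, it follows that
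\[ \C^r\oplus W''\cong\C^{r+1}\oplus E_i\quad\text{over }O_i, \]
for a bundle $E_i$ of rank $\rank W''-1$. Comparing Chern classes, we see that $\eu(W'')$ restricts to zero on $O_i$.

Let $S_w(x,\zeta):=S(w(x),\zeta)$, and let $O_0\subseteq S^k\times Z$ be the open set on which $S_w\ne0$. It contains $S^k\times\partial Z$. If $(x,\zeta)\notin O_0$, then $\pi_\zeta(w(x))\delta_1$ is a unit vector proportional to $\delta_{k+1}$, and so
\[ \big\langle\pi_\zeta(|w(x)-1|^2)\delta_1,\delta_1\big\rangle=2. \]
By \eqref{SupportEq}, $\zeta\in O_i$ for some $i\geq1$. Thus the open sets $O_0$ and $S^k\times O_i$, for $1\le i\le R$, cover $S^k\times Z$.

The class $\eu(S_w)$ comes from $H^*(S^k\times Z,O_0)$, and for each $i\geq1$ the class $\eu(W'')$ comes from $H^*(S^k\times Z,S^k\times O_i)$. The product of these $R+1$ relative classes lies in $H^*(S^k\times Z,S^k\times Z)=0$. Hence
\[ \eu(S_w)\,\eu(W'')^R=0\quad\text{in }H^*(S^k\times Z,\ S^k\times\partial Z). \]
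Since $\eu(W'')$ is pulled back from $Y^{k+1}$, taking the slant product with the fundamental class of $S^k\times[0,1]^k$ gives the assertion.
\end{proof}

\section{A simple algebra without locally finite nuclear dimension}\label{SimpleSect}

We define algebras $A_n=A(Y_n,f_n)$, with $f_n\in M_{N_n}(C(Y_n))$, and unital embeddings $\phi_n\colon A_n\to A_{n+1}$. Let $Y_0$ be a point and let $N_0=0$, so that $A_0=Q_{Y_0}$. As each $A_n$ is constructed, we choose a dense sequence $(a_{n,j})_{j\geq0}$ in it, and we identify the earlier algebras with their images in $A_n$.

Suppose that $A_n$ has been defined. It is residually finite-dimensional, so it has a unital representation $\rho_n\colon A_n\to M_{d_n}$ with
\begin{equation}\label{Dense}
\|\rho_n(a_{m,j})\|\ge\tfrac12\|a_{m,j}\|\qquad\text{for all }m,j\le n.
\end{equation}
Passing to a multiple of $\rho_n$, we may assume that $d_n\ge2^n(1+\rank f_n)$. Put
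\[ D_n:=d_n(N_n+1)^3, \]
and let $\ell_n\in M_{D_n+1}(C(\C P^{D_n}))$ be the projection onto the tautological line bundle. Define
\[ Y_{n+1}:=Y_n\times\C P^{D_n},\qquad f_{n+1}:=f_n\oplus(1_{d_n}\otimes\ell_n),\qquad N_{n+1}:=N_n+d_n(D_n+1). \]
The coordinate projection $Y_{n+1}\to Y_n$ induces an embedding $\iota_n$ of $A_n$ into the corner of $A_{n+1}$ determined by $1\oplus f_n$. Set
\[ \phi_n(a):=\iota_n(a)\oplus(\rho_n(a)\otimes\ell_n),\qquad A:=\varinjlim(A_n,\phi_n). \]
We continue to write $p_1,p_2,p_3$ for the images in $A$ of the three projections in $A_0$. By induction, their images in $A_n$ have the form required in Proposition \ref{Detect}.

\begin{prop}\label{LimitProps}
The algebra $A$ is simple, separable, unital, nuclear and quasidiagonal. It satisfies the UCT and has a unique tracial state.
\end{prop}

\begin{proof}
Each $A_n$ is separable, unital, nuclear and residually finite-dimensional, and satisfies the UCT. The connecting maps are unital and injective. Hence $A$ is separable, unital, nuclear and quasidiagonal, satisfies the UCT, and has a tracial state.

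A nonzero closed ideal of $A$ contains a nonzero element $a$ of some $A_m$. By \eqref{Dense}, $\rho_n(a)\ne0$ for some $n\ge m$. Multiplying $\phi_n(a)$ on both sides by elements of $M_{d_n}\otimes\ell_n\subseteq A_{n+1}$, we find that the ideal contains $1_{d_n}\otimes\ell_n$. This projection vanishes nowhere on $\Omega_{Y_{n+1}}$, so it is full in the matrices over $C(\Omega_{Y_{n+1}})$, and therefore in $A_{n+1}$. Thus $A$ is simple.

Let $\tau$ be a tracial state on $A$. The elements of $A_{n+1}$ with entries in $C(\Omega_{Y_{n+1}})$ form the endomorphism algebra of a vector bundle of constant rank. On this subalgebra, $\tau$ is the integral of the normalized fibrewise trace against a probability measure. Therefore
\[ \tau(\iota_n(1))=\frac{1+\rank f_n}{1+\rank f_n+d_n}\le2^{-n}, \]
and so $|\tau(a)-\mathrm{tr}(\rho_n(a))|\le2^{1-n}\|a\|$ for all $a\in A_n$, where $\mathrm{tr}$ is the normalized trace on $M_{d_n}$. Letting $n\to\infty$ shows that $\tau$ is unique.
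\end{proof}

\begin{thm}\label{Main}
There is a simple, separable, unital, nuclear, quasidiagonal \Cs-algebra $A$, which satisfies the UCT and has a unique tracial state, and there are projections $p_1,p_2,p_3\in A$, with the following property. If $q_1,q_2,q_3\in A$ are projections with $q_i$ homotopic to $p_i$, then every \Cs-subalgebra of $A$ containing $q_1,q_2,q_3$ has infinite nuclear dimension.

Consequently, $A$ does not have locally finite nuclear dimension. In particular, it is neither approximately subhomogeneous nor locally subhomogeneous.
\end{thm}

\begin{proof}
Let $A$ and $p_1,p_2,p_3$ be as above. Suppose that a subalgebra $B\subseteq A$ contains $q_1,q_2,q_3$ and that $\dn B\le d<\infty$. Since $N_n\to\infty$, we can choose $n$ so large that the numbers
\[ k:=N_n,\qquad r:=(k+1)^2,\qquad R:=(d+1)(2r+1) \]
satisfy
\begin{equation}\label{Choice}
k>2^{d+1}(1+\lceil\log_2r\rceil)\qquad\text{and}\qquad R+1\le(k+1)^3.
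\end{equation}

Apply Proposition \ref{Support} to $\xi_k(q_1,q_2,q_3)\in\pi_k(U(B))$. In $\pi_k(U(A))$ this class equals $\xi_k(p_1,p_2,p_3)$. We obtain an integer $\mu\ge1$, a based map $w\colon S^k\to U(A)$ representing $\mu\,\xi_k(p_1,p_2,p_3)$, and order zero maps $\theta_1,\dots,\theta_R\colon M_{r+1}\to A$, such that
\[ |w(x)-1|^2\le\frac34+4\sum_{i=1}^R\theta_i(e_{11})\qquad\text{for all }x\in S^k. \]
By compactness of $S^k$ and (N3), we may perturb $w$ and the $\theta_i$ so that they take values in $A_m$ for some $m>n$. If the perturbation is small enough, then the homotopy class of $w$ is unchanged and \eqref{SupportEq} holds. Since $\pi_k(U(\,\cdot\,))$ commutes with inductive limits, we may increase $m$ so that
\[ [w]=\mu\,\xi_k(p_1,p_2,p_3)\quad\text{in }\pi_k(U(A_m)). \]

We now apply Section \ref{EulerSect} to $A_m=A(Y_m,f_m)$, with this value of $k$. For $1\le i\le k+1$ and $0\le j<m$, let $L_{ij}$ be the tautological line bundle of the factor $\C P^{D_j}$ in the $i$-th copy of $Y_m$. Then $W=W'\oplus W''$, where
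\[ W':=\bigoplus_{i=1}^{k+1}\ \bigoplus_{j<n}L_{ij}^{\oplus d_j},\qquad W'':=\bigoplus_{i=1}^{k+1}\ \bigoplus_{n\le j<m}L_{ij}^{\oplus d_j}. \]
The bundle $W'$ comes from $k+1$ copies of $f_n\in M_{N_n}(C(Y_n))$. So $\C^{k+1}\oplus W'$ embeds in the trivial bundle of rank $(k+1)(1+N_n)=r$. Propositions \ref{Detect} and \ref{Vanish} now give
\[ \pm\mu\,\eu(W)\,\eu(W'')^R=\kappa(h([w]))\,\eu(W'')^R=0. \]

On the other hand, with $\eta_{ij}:=\eu(L_{ij})$ we have
\[ H^*(Y_m^{k+1})=\Q[\eta_{ij}]/(\eta_{ij}^{D_j+1}) \]
and
\[ \eu(W)\,\eu(W'')^R=\prod_{i=1}^{k+1}\Big(\prod_{j<n}\eta_{ij}^{d_j}\prod_{n\le j<m}\eta_{ij}^{(R+1)d_j}\Big). \]
For every $j$ we have $d_j\le D_j$. For $j\ge n$, \eqref{Choice} gives
\[ (R+1)d_j\le(N_n+1)^3d_j\le D_j. \]
The monomial above is therefore nonzero. This contradiction proves the first assertion.

A subalgebra which contains $p_1,p_2,p_3$ to within a small enough tolerance contains projections $q_i$ with $\|q_i-p_i\|<1$, and such $q_i$ are homotopic to $p_i$. So $A$ does not have locally finite nuclear dimension. The last statement follows from \cite{NgWinter}, as recalled in Section \ref{PrelimSect}.
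\end{proof}

\begin{cor}
No \Cs-algebra which is stably isomorphic or homotopy equivalent to $A$ has locally finite nuclear dimension. In particular, no nonzero hereditary subalgebra of $A\otimes\K$ is approximately subhomogeneous.
\end{cor}

\begin{proof}
Let $C$ have locally finite nuclear dimension. Suppose first that $C\otimes\K\cong A\otimes\K$, and view $A$ as a corner of $A\otimes\K$. By (N1), there is a subalgebra $B\subseteq A\otimes\K$ of finite nuclear dimension which contains $1_A,p_1,p_2,p_3$ to within any prescribed tolerance. After conjugating $B$ by a unitary close to $1$, we may assume that $1_A\in B$. Then $1_AB1_A\subseteq A$ has finite nuclear dimension and nearly contains $p_1,p_2,p_3$, contrary to Theorem \ref{Main}. Every nonzero hereditary subalgebra of $A\otimes\K$ is stably isomorphic to $A$ by Brown's theorem \cite{Brown}, so this also proves the last statement.

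Suppose next that $\alpha\colon A\to C$ and $\beta\colon C\to A$ are $*$-homomorphisms with $\beta\alpha$ homotopic to the identity. Choose a subalgebra $B\subseteq C$ of finite nuclear dimension containing projections $q_i$ with $\|q_i-\alpha(p_i)\|<1$. Then $\beta(B)$ has finite nuclear dimension and $\beta(q_i)$ is homotopic to $p_i$, again contrary to Theorem \ref{Main}.
\end{proof}

\begin{remark*}
Simple, separable, unital, nuclear, $\mathcal Z$-stable algebras have finite nuclear dimension \cite{CETWW}, so $A$ is not $\mathcal Z$-stable. By the classification theorem (see \cite{CGSTW}) and Elliott's models \cite{Elliott}, $A\otimes\mathcal Z$ is ASH. Thus $\mathcal Z$-stability cannot be omitted from the statement that stably finite classifiable \Cs-algebras are ASH, even when the trace is unique. Our argument does not decide whether an example exists with stable rank one, or whether $A$ is an inductive limit of type I algebras.
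\end{remark*}

\end{document}
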